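# Tarry's problem in all dimensions and sharp Fourier restriction for Parsell–Vinogradov manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the singular integral of Tarry's problem in $d$ variables and degree $k$ has convergence exponent $\binom{k+d}{d+1}+d$. This settles a problem posed by Arkhipov, Karatsuba and Chubarikov in 1979. We also determine the full range of $L^q\to L^p$ Fourier extension estimates for the Parsell–Vinogradov manifolds, including the critical line. The main step bounds log canonical thresholds by combining Fourier sums over finite local rings with a pivoting recursion.

## 1. Introduction

Let $A_k=\{\alpha\in\mathbb N_0^d:1\le|\alpha|\le k\}$ and $N=|A_k|$. Put $\phi(x)=(x^\alpha)_{\alpha\in A_k}$, $P_\xi(x)=\xi\cdot\phi(x)$ and $e(t)=e^{2\pi it}$. For $\xi\in\mathbb R^N$ define

$$Ef(\xi)=\int_{\mathbb R^d}f(x)\,e(P_\xi(x))\,dx,\qquad I=E\mathbf 1_{[0,1]^d}.$$

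The *convergence exponent of Tarry's problem* is $p_{d,k}=\inf\{p:I\in L^p(\mathbb R^N)\}$. Write

$$m=m_k=\binom{k+d}{d+1},\qquad p_*=m+d.$$

### Previous results

Hua [H] asked for the value of $p_{1,k}$. Arkhipov, Karatsuba and Chubarikov [AKC] proved $p_{1,k}=p_*$ and posed the problem in higher dimensions. The equality $p_{d,k}=p_*$ was proved for $k=2$ by Mockenhaupt [Mo], and for $d=2$ by Basu, Guo, Zhang and Zorin-Kranich [BGZZ]. For $d,k\ge3$ the best general bounds were

$$m+d\ \le\ p_{d,k}\ \le\ dm+d.$$

The upper bound is from [AKC]. The lower bound is a recent result of Bi and Sun [BS], who expected it to be sharp. It improves Ikromov's bound $m+1$ [I].

The full range of $L^q\to L^p$ bounds for $E$ was known for $d=1$ (Drury [D]) and for $k=2$ (Oberlin [O]). For $d=2$, [BGZZ] gives the $L^\infty\to L^p$ bound when $p$ exceeds the least even integer that is at least $p_*$.

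### New results

**Theorem 1.** *Let $d\ge2$ and $k\ge3$. Then $I\in L^p(\mathbb R^N)$ if and only if $p>p_*$.*

Together with the known cases, this gives $p_{d,k}=\binom{k+d}{d+1}+d$ for all $d\ge1$ and $k\ge2$. The value is new for all $d,k\ge3$.

**Theorem 2.** *Let $d\ge2$, $k\ge3$ and $1\le p,q\le\infty$. The estimate $\|Ef\|_p\lesssim\|f\|_q$ holds for all $f$ supported in $[0,1]^d$ if and only if*

$$p>p_*\qquad\text{and}\qquad \frac1q+\frac mp\le1 .$$

*If $p>p_*$ and $1/q+m/p=1$, it holds for all $f\in L^1\cap L^q(\mathbb R^d)$.*

Theorem 2 is new for $d=2$ as well.

### Method

The starting point is Xie's work on Gram maps [X]. Xie bounds moments of quadratic Fourier sums over finite local rings by two moves: remove a common valuation, or use a unit pivot to eliminate a row. Lang–Weil and jet schemes then give log canonical thresholds.

In higher degree there is no Gauss sum formula and no Schur complement, but both moves have substitutes (§2). Removal of the valuation becomes a rescaling within a dichotomy of Bourgain–Guth type [BG]. The Schur complement becomes a degeneration that deletes a linearly independent set of monomials.

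Section 3 finds an order of deletion that loses nothing. Sections 4 and 5 deduce a multilinear estimate over $\mathbb R$, and §§6–7 pass to the linear estimate. Section 8 proves necessity.

### Standard facts

For a holomorphic map $G$ defined near $z\in\mathbb C^n$, let $\operatorname{lct}_zG$ be the supremum of the $c$ for which $|G|^{-2c}$ is integrable near $z$. It depends only on the ideal generated by the components of $G$.

**(F1)** [DK] The threshold does not increase on restriction to a submanifold. It is additive for pairs of maps in disjoint sets of variables. In a holomorphic family, $\operatorname{lct}_0G_0\le\liminf_{\tau\to0}\operatorname{lct}_0G_\tau$.

**(F2)** [Mu, ELM] Let $G$ be a polynomial map with $G(z)=0$. Let $X_L$ be the scheme of solutions of $G=0$ in $(\mathbb C[t]/t^L)^n$, and $X_L(z)$ the subscheme of solutions reducing to $z$. Then

$$\dim X_L(z)\le L(n-\operatorname{lct}_zG),\qquad \inf_{z'}\operatorname{lct}_{z'}G=n-\lim_{L\to\infty}\frac{\dim X_L}{L}.$$

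**(F3)** If $G$ is a real polynomial map, $z$ is real and $\operatorname{lct}_zG>c$, then $\operatorname{vol}\{|G|\le\lambda\}\lesssim\lambda^c$ in a real neighbourhood of $z$. This follows by changing variables on a log resolution defined over $\mathbb R$.

**(F4)** [SW, Proposition 2.1] $|I(\xi)|\lesssim(1+|\xi|)^{-1/k}$.

For an invertible affine map $g$ of $\mathbb R^d$, write $|g|$ for the absolute value of its determinant. Define $g^*\xi$ by $P_{g^*\xi}=P_\xi\circ g-P_\xi(g(0))$. Then

$$|Ef(\xi)|=|g|\,|E(f\circ g)(g^*\xi)|,\qquad |\det g^*|=|g|^m. \tag{1}$$

It suffices to check the second identity for translations, orthogonal maps and diagonal maps.

Throughout, $d\ge2$, the vectors $e_1,\dots,e_d$ are the standard basis, and $e_0=0$.

## 2. The pivoting recursion

For a finite set $A\subset\mathbb N_0^d$ put $\mu_b(A)=\sum_{\alpha\in A}\alpha_b$. Let $\Lambda(d,k)=\{\alpha\in\mathbb N_0^d:|\alpha|=k\}$. For every $b$,

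$$\mu_b(A_k)=m_k,\qquad \mu_b(\Lambda(d,k))=M(d,k):=\binom{k+d-1}{d}=m_k-m_{k-1}.$$

In this section $A=A_{k-1}\cup U$, where $k\ge2$ and $U\subset\Lambda(d,k)$. Define a map on $\mathbb C^{2sd}$ by

$$F_{A,s}(x_1,y_1,\dots,x_s,y_s)=\Big(\sum_{i=1}^s(x_i^\alpha-y_i^\alpha)\Big)_{\alpha\in A}.$$

Call $(A,s)$ **good** if $\operatorname{lct}_zF_{A,s}\ge|A|$ at every point $z$. Let $z_0$ be the point with $x_i=y_i=0$ for $i<s$ and $x_s=y_s=\mathbf 1=(1,\dots,1)$.

**Lemma 3.** *Suppose that $2s\ge\mu_b(A)+1$ for every $b$, and that $\operatorname{lct}_{z_0}F_{A,s}\ge|A|$. Then $(A,s)$ is good.*

*Proof.* Put $n=2sd$ and fix $L$. The schemes $X_L$ and $X_L(z_0)$ for $F_{A,s}$ are defined over $\mathbb Z$. Choose a prime modulo which both have the same dimension as over $\mathbb C$, and let $Q$ run through its powers. Implied constants in this proof may depend on $L$ and the prime, but not on $Q$.

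Let $\mathcal O=\mathbb F_Q[[t]]$, with Haar measure $1$. Let $\psi$ be an additive character of $\mathbb F_Q((t))$ that is trivial on $\mathcal O$ but not on $t^{-1}\mathcal O$. For $a\in\mathbb N_0^d$ put

$$S(\xi)=\int_{\mathcal O^d}\psi\Big(\sum_{\alpha\in A}\xi_\alpha x^\alpha\Big)dx,\qquad \Omega_a=\prod_{\alpha\in A}t^{a\cdot\alpha-L}\mathcal O,\qquad J(a)=\int_{\Omega_a}|S|^{2s}d\xi .$$

Orthogonality gives $J(0)=Q^{L(|A|-n)}\#X_L(\mathbb F_Q)$.

For $u\in\mathbb F_Q^d$, let $S_u$ be the part of $S$ where $x\equiv u\pmod t$. For a nonempty $\Gamma\subset\{1,\dots,d\}$ and $c\in\mathbb F_Q^\Gamma$, let $S_{\Gamma,c}$ be the part where $x_b\equiv c_b$ for all $b\in\Gamma$. Write $u\pitchfork v$ if $u_b\ne v_b$ for every $b$.

Given $\xi$, choose $u$ maximizing $|S_u(\xi)|$. Inclusion–exclusion gives

$$S=\sum_{\Gamma\ne\emptyset}(-1)^{|\Gamma|+1}S_{\Gamma,u|_\Gamma}+\sum_{v\pitchfork u}S_v.$$

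Hence, for all $\xi$,

$$|S|^{2s}\lesssim\sum_{\Gamma,c}|S_{\Gamma,c}|^{2s}+Q^{2sd}\sum_{u\pitchfork v}|S_u|^{2s-2}|S_v|^2. \tag{2}$$

Translating $x$ by an element of $\mathcal O^d$ acts unipotently on $\xi$ and preserves each $\Omega_a$. Replacing $x_b$ by $tx_b$ for $b\in\Gamma$ maps $\Omega_a$ onto $\Omega_{a+\mathbf 1_\Gamma}$, with Jacobian $\prod_{b\in\Gamma}Q^{-\mu_b(A)}$. Therefore

$$\sum_c\int_{\Omega_a}|S_{\Gamma,c}|^{2s}=J(a+\mathbf 1_\Gamma)\prod_{b\in\Gamma}Q^{1+\mu_b(A)-2s}\le J(a+\mathbf 1_\Gamma).$$

If $u\pitchfork v$, the substitution $x_b\mapsto u_b+(v_b-u_b)x_b$ preserves $\Omega_0\supset\Omega_a$ and its measure. So

$$\int_{\Omega_a}|S_u|^{2s-2}|S_v|^2\le\int_{\Omega_0}|S_0|^{2s-2}|S_{\mathbf 1}|^2=Q^{L(|A|-n)}\#X_L(z_0)(\mathbb F_Q)\lesssim1.$$

The last step uses the hypothesis at $z_0$, (F2) and the Lang–Weil upper bound [LW].

Integrating (2) now gives

$$J(a)\lesssim\sum_{\Gamma\neq\emptyset}J(a+\mathbf 1_\Gamma)+Q^{(2s+2)d}.$$

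If $\sum_ba_b\ge L|A|$, then $J(a)\le\operatorname{vol}\Omega_a\le1$. The recursion therefore stops at a depth independent of $Q$, and $J(0)\lesssim Q^{(2s+2)d}$. Lang–Weil gives

$$\dim X_L\le L(n-|A|)+(2s+2)d.$$

Divide by $L$, let $L\to\infty$ and apply (F2). ∎

Call a nonempty set $B\subset U$ a **pivot** of $U$ if there is $w\in\mathbb Z^d$ such that

$$\beta\notin\operatorname{span}\{\alpha\in U\setminus\{\beta\}:w\cdot\alpha\ge w\cdot\beta\}\qquad\text{for every }\beta\in B.$$

**Lemma 4.** *Let $B$ be a pivot of $U$ and let $s\ge2$. If $(A\setminus B,s-1)$ is good and $2s\ge\mu_b(A)+1$ for every $b$, then $(A,s)$ is good.*

*Proof.* Adding a multiple of $\mathbf 1$ to $w$ does not change the order on $U$. So we may assume that $w$ has positive entries, and that $w\cdot\alpha<w\cdot\beta$ for all $\alpha\in A_{k-1}$ and $\beta\in B$.

For each $\beta\in B$ choose $\eta_\beta\in\mathbb Q^d$ such that $\beta\cdot\eta_\beta=1$, and $\alpha\cdot\eta_\beta=0$ whenever $\alpha\in A\setminus\{\beta\}$ and $w\cdot\alpha\ge w\cdot\beta$. The $\eta_\beta$ are linearly independent by triangularity.

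Let $z$ denote the first $s-1$ pairs of variables, and let $F_\alpha(z)$ be the components of $F_{A,s-1}$. For $\tau\neq0$, multiply the $b$-th coordinate of each point in $z$ by $\tau^{w_b}$, and set

$$y_s=\mathbf 1,\qquad x_s=\exp\Big(\sum_{\beta\in B}\tau^{w\cdot\beta}\theta_\beta\eta_\beta\Big),$$

where $\exp$ acts coordinatewise. This parametrizes a submanifold through $z_0$. After division by $\tau^{w\cdot\alpha}$, the $\alpha$-component of $F_{A,s}$ becomes

$$F_\alpha(z)+\tau^{-w\cdot\alpha}\Big(\exp\Big(\sum_{\beta\in B}\tau^{w\cdot\beta}\theta_\beta\,\alpha\cdot\eta_\beta\Big)-1\Big).$$

This extends holomorphically to $\tau=0$. Its value there is $F_\alpha(z)+\theta_\alpha$ for $\alpha\in B$, and $F_\alpha(z)$ otherwise. Take the $F_\beta+\theta_\beta$ as new coordinates. By (F1),

$$\operatorname{lct}_{z_0}F_{A,s}\ge|B|+\operatorname{lct}_0F_{A\setminus B,s-1}\ge|A|.$$

Lemma 3 completes the proof. ∎

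## 3. A balanced order of deletion

A **peeling** of $U$ is a chain $U=U_0\supset U_1\supset\dots\supset U_T=\emptyset$ in which each $U_i\setminus U_{i+1}$ is a pivot of $U_i$. We use two sources of pivots.

**(P1)** A nonempty linearly independent set of the form $\{\alpha\in U:w\cdot\alpha\ge t\}$ is a pivot. Moreover, any independent set of this form, even an empty one, lies in a pivot that is a basis of $\operatorname{span}U$, provided $U\neq\emptyset$. To see this, scale and perturb $w$ so that it is injective on $U$, and choose a basis greedily in decreasing order of $w$.

**(P2)** Suppose that the elements of $U$ with largest first coordinate form the set $\{j\}\times Y$, and that $B$ is a pivot of $Y$ with weight $w'$. Then $\{j\}\times B$ is a pivot of $U$, with weight $(w_1,w')$ for large $w_1$.

The **$a$-th row** of $\Lambda(d,k)$ is

$$\{\alpha\in\Lambda(d,k):\alpha_a\ge k-1\}=\{(k-1)e_a+e_b:1\le b\le d\}.$$

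By (P1), its intersection with any $U$ is empty or a pivot. Let $\Lambda^\circ(d,k)$ be the complement of all the rows. For $k\ge3$ the rows are disjoint, so

$$\mu_b(\Lambda^\circ(d,k))=M(d,k)-kd .$$

Define $\sigma(d,3)=d$ for $d\ne3$, and $\sigma(3,3)=2$. For $k\ge4$ define $\sigma(d,k)=4$ if $d\le3$, and $\sigma(d,k)=3$ if $d\ge4$. In all cases $\sigma\ge2$.

**Lemma 5.** *Let $d\ge2$, $k\ge3$ and $M=M(d,k)$. Then $\Lambda^\circ(d,k)$ has a peeling with*

$$2T\le M-2d-\sigma(d,k), \tag{3}$$

$$\mu_b(U_i)+2i\le M-d-3\qquad(0\le i<T,\ 1\le b\le d). \tag{4}$$

*Proof.* **Case $k=3$.** The set $\Lambda^\circ(d,3)$ consists of the indicator vectors of triples in $\{1,\dots,d\}$, and $M=\binom{d-1}2+3d$. For $d=2$ it is empty. For $d=3,4$ it is linearly independent, and one step suffices. In these cases (3) and (4) are immediate.

Let $d\ge5$. Split the indices into two cyclically ordered halves, of sizes $\lceil d/2\rceil$ and $\lfloor d/2\rfloor$. In round $j=1,2,\dots$, run through the pairs that lie in one half at cyclic distance $j$. There are at most $d$ such pairs.

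For each pair $\{a,c\}$, remove a pivot that is a basis of the span of the current set and contains all remaining triples through $\{a,c\}$. This is possible by (P1) with $w=e_a+e_c$. Stop when the set is empty. This happens, because every triple has two elements in one half.

A family of triples of rank $r$ lies in an affine space of dimension $r-1$, so it projects injectively onto some $r-1$ coordinates. Its size is therefore at most

$$g(r)=\sum_{j\le3}\binom{r-1}j=\binom r3+r.$$

Let $r(u)$ be the least $r$ with $g(r)\ge u$. A step taken from a set of size $u$ removes at least $r(u)$ elements, and $r(u)$ is nondecreasing. Writing $H_d=\sum_{r\le d}1/r$, we get

$$T\le\sum_{u=1}^{\binom d3}\frac1{r(u)}\le\sum_{r=1}^d\frac{g(r)-g(r-1)}r-1=\frac{d(d-5)}4+2H_d-1 .$$

For $d=5,6,7$ this gives $T\le3,5,7$ respectively. For $d\ge8$ we have $4H_d\le d+3$. In every case $2T\le\binom{d-1}2$, which is (3).

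This also proves (4) when $\mu_b(U_i)=0$. Suppose that $\mu_b(U_i)>0$, and that the step from $U_i$ belongs to round $j+1$. Let $h$ be the size of the half containing $b$, and put $h'=d-h$. Then $2j\le\min(h,h')-1$. After $j$ rounds, the number of remaining triples through $b$ is at most

$$\binom{h-1-2j}2+(h-1-2j)h'+\frac{h'(h'-1-2j)}2=\binom{d-1}2-2jd+j(2j+3-h').$$

The last term is at most $2j\le d-2$. The first $j$ rounds take at most $jd$ steps. At most $d-1$ further steps precede $U_i$. Each of them removes a basis, and so lowers $\mu_b$ by at least one. Hence

$$\mu_b(U_i)+2i\le\binom{d-1}2+(d-2)+(d-1)=M-d-3 .$$

**Case $k\ge4$, $d=2$.** Remove the $k-3$ elements one at a time, in decreasing order of $\alpha_1$. Each step lowers both $\mu_b$ by at least two, so $\mu_b(U_i)+2i\le M-2k$. Also $2(k-3)\le k(k+1)/2-8$. These give (4) and (3).

**Case $k\ge4$, $d\ge3$.** We use induction on $d$. Put $n=d-1$ and $M_j=M(n,j)$. Since $\sum_{j=1}^kM_j=M$, $M_1=1$ and $M_2=n+1$, we have

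$$\sum_{j=3}^kM_j=M-n-2. \tag{5}$$

Write $\Lambda^\circ(d,k)=\bigsqcup_{j=2}^k\{k-j\}\times Y_j$. Here $Y_j=\Lambda(n,j)$ for $j\le k-2$, the set $Y_{k-1}$ is $\Lambda(n,k-1)$ without its $n$ vertices, and $Y_k=\Lambda^\circ(n,k)$.

Using (P2), peel $Y_2,\dots,Y_k$ in this order:

- For $Y_2$, remove the $n$ rows.
- For $Y_j$ with $3\le j<k$, remove the $n$ rows and then use the inductive peeling of $\Lambda^\circ(n,j)$.
- For $Y_k$, use the inductive peeling.

Twice the number of steps is at most $2n$, $M_j-\sigma(n,j)$ and $M_k-2n-\sigma(n,k)$ respectively. By (5),

$$2T\le M-2d-\big(\sigma(n,3)+\sigma(n,k)-n\big)=M-2d-\sigma(d,k).$$

Next we check (4) for $b\ge2$. While $Y_2$ is being peeled,

$$\mu_b(U_i)+2i\le M-kd+2n-2\le M-d-3.$$

For $3\le j<k$, the peeling of $Y_j$ on its own satisfies $\mu_b+2i\le M_j+2n-2$. This is clear during the row steps, and follows from the inductive hypothesis afterwards. Adding the earlier steps and the untouched later sets gives

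$$\mu_b(U_i)+2i\le2n+\sum_{l=3}^kM_l+(2n-2)-kn=M-(k-3)n-4\le M-d-3.$$

While $Y_k$ is being peeled,

$$\mu_b(U_i)+2i\le2n+\sum_{l=3}^kM_l-\sigma(n,3)-n-3=M-5-\sigma(n,3)\le M-d-3,$$

because $\sigma(n,3)\ge n-1$.

Finally let $b=1$. While $j\le k-2$, each step lowers $\mu_1$ by at least two, so $\mu_1(U_i)+2i\le M-kd$. After that it suffices to show $\mu_1(U_i)\le\mu_2(U_i)$. This is trivial for $j=k$. For $j=k-1$ we have $\mu_1(U_i)\le|Y_{k-1}|$ and $\mu_2(U_i)\ge M_k-kn$, and

$$M_k-kn-|Y_{k-1}|=M_{k-1}-(k-1)n=\mu_1(\Lambda^\circ(n,k-1))\ge0.\qquad∎$$

Put $A_k^\circ=A_{k-1}\cup\Lambda^\circ(d,k)$.

**Proposition 6.**

*(i) For $k\ge3$, the pair $(A_k^\circ,s)$ is good if $2s\ge m_k-d-2$.*

*(ii) For $k\ge2$, the pair $(A_k,s)$ is good if $2s\ge m_k+d$.*

*Proof.* We prove both statements by induction on $k$.

For (i), take the peeling of Lemma 5. By (3), $2(s-T)\ge m_{k-1}+d$. So $(A_{k-1},s-T)$ is good, by (ii) in degree $k-1$. By (4), for $i<T$,

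$$2(s-i)\ge m_{k-1}+M-d-2-2i\ge\mu_b(A_{k-1}\cup U_i)+1.$$

Apply Lemma 4 for $i=T-1,\dots,0$.

For (ii), the pair $(A_k^\circ,s-d)$ is good. For $k\ge3$ this follows from (i). For $k=2$ we have $A_2^\circ=A_1$ and $s-d\ge1$, so the map is a linear surjection.

Let $A^{(i)}$ be $A_k$ with the first $i$ rows removed. Then $\mu_b(A^{(i)})\le m_k-i$, while $2(s-i)\ge m_k-i+1$ for $i\le d-1$. Apply Lemma 4 for $i=d-1,\dots,0$. ∎

## 4. A local multilinear estimate

From now on $k\ge3$. For functions $f_0,\dots,f_d$, define the weighted geometric mean

$$W=\Big(|Ef_0|^{m-d}\prod_{a=1}^d|Ef_a|^2\Big)^{1/p_*}.$$

We always take $\rho$ so small that a ball of radius $2\rho$ in $\mathbb R^d$ has volume at most $1/2$.

**Lemma 7.** *For every $\varepsilon>0$ there is $\rho>0$ such that, whenever $|f_j|\le\mathbf 1_{B(e_j,2\rho)}$ for all $j$ and $R\ge1$,*

$$\int_{|\xi|\le R}W^{p_*}\lesssim R^\varepsilon\|f_0\|_1\prod_{a=1}^d\|f_a\|_2^2 .$$

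*Proof.* Choose $s$ with $2s\in\{m-d-2,\,m-d-1\}$. For $x,y\in(\mathbb C^d)^d$ put

$$\Phi(z,x,y)=F_{A_k,s}(z)+\sum_{a=1}^d\big(\phi(x_a)-\phi(y_a)\big),\qquad \mathbf e=(e_1,\dots,e_d).$$

Consider the holomorphic family $\tau^{-|\alpha|}\Phi_\alpha(\tau z,\mathbf e+\tau^k\theta,\mathbf e)$, indexed by $\alpha\in A_k$. At $\tau=0$, its components with $\alpha\in A_k^\circ$ are those of $F_{A_k^\circ,s}(z)$. The component with $\alpha=(k-1)e_a+e_b$ is a function of $z$ plus a nonzero multiple of $\theta_{a,b}$. By (F1) and Proposition 6(i),

$$\operatorname{lct}_{(0,\mathbf e)}\Phi(\cdot,\cdot,\mathbf e)\ge d^2+|A_k^\circ|=N .$$

We need a volume bound that is uniform in $y$. For real $y$, let $V(y,\lambda)$ be the volume of the set of $(z,x)\in B(0,2\rho)^{2s}\times\prod_aB(e_a,2\rho)$ with $|\Phi(z,x,y)|\le\lambda$.

Fix an integer $r\ge(d^2+1)/\varepsilon$. The map $(\Phi(z^i,x^i,y))_{i=1}^r$ has threshold at least $rN$ at the point $z^i=0$, $x^i=y=\mathbf e$. This follows from (F1) by restricting to $y=\mathbf e$. By (F3), for small $\rho$,

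$$\int_{\prod_aB(e_a,3\rho)}V(y,\lambda)^r\,dy\lesssim\lambda^{rN-1}.$$

Also $V(y,\lambda)\le V(y',C\lambda)$ when $|y-y'|\le\lambda$. So for $y\in\prod_aB(e_a,2\rho)$ and $\lambda\le\rho$ we have $\lambda^{d^2}V(y,\lambda)^r\lesssim\lambda^{rN-1}$, and hence

$$V(y,\lambda)\lesssim\lambda^{N-\varepsilon}.$$

We may assume $R\ge1/\rho$. Majorize the indicator of $\{|\xi|\le R\}$ by $\Psi(\xi/R)$, where $\Psi\ge0$ is a Schwartz function whose Fourier transform is supported in the unit ball. Put $f(x)=\prod_{a\ge1}|f_a(x_a)|$. Expanding the even powers gives

$$\int_{|\xi|\le R}|Ef_0|^{2s}\prod_a|Ef_a|^2\lesssim R^N\int_{|\Phi|\le1/R}f(x)f(y)\,dz\,dx\,dy\le R^N\int f(y)^2\,V(y,1/R)\,dy .$$

Here $z$ ranges over $B(0,2\rho)^{2s}$. The last step uses $2f(x)f(y)\le f(x)^2+f(y)^2$ and symmetry. Finally, $|Ef_0|^{m-d-2s}\le\|f_0\|_1$. ∎

## 5. A global multilinear estimate

We remove the factor $R^\varepsilon$ by a version of Tao's sparse-ball argument [T].

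**Proposition 8.** *For every $p>p_*$ there is $\rho>0$ such that, whenever $|f_j|\le\mathbf 1_{B(e_j,\rho)}$ for all $j$,*

$$\int_{\mathbb R^N}W^p\lesssim\prod_{j=0}^d\|f_j\|_1 .$$

*Proof.* Put $C_1=k(p_*+1+2kN)$. Choose an integer $K$, and then $\varepsilon>0$, so that

$$\eta:=2kN/K+\varepsilon C_1^K<p-p_*.$$

Take $\rho$ from Lemma 7. Since $W\le1/2$, it suffices to prove

$$|\{W>\lambda\}|\lesssim\lambda^{-p_*-\eta}\prod_j\|f_j\|_1\qquad(0<\lambda\le1/2). \tag{6}$$

Let $X\subset\{W>\lambda\}$ be a $1$-separated set of $n$ points. By (F4), the Gram matrix of the functions $e(P_\xi)$, $\xi\in X$, in $L^2([-2,2]^d)$ has row sums $O(n^{1-1/(kN)})$. Schur's test gives

$$n\lambda^2\le\sum_j\sum_{\xi\in X}|Ef_j(\xi)|^2\lesssim n^{1-1/(kN)}.$$

So $n\lesssim\lambda^{-2kN}$. Now take $X$ maximal, so that the unit balls about its points cover $\{W>\lambda\}$.

Put $R_0=1/\lambda$ and $R_{l+1}=R_l^{C_1}$. For $\xi\in X$, let $l<K$ be least such that

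$$\#(X\cap B(\xi,R_{l+1}))\le n^{(l+1)/K}.$$

Then $\#(X\cap B(\xi,R_l))\ge n^{l/K}$. This divides $X$ into $K$ classes.

Fix the class $l$, and take a maximal subset $\{\xi_i\}$ of it with mutual distances greater than $2R_l$. The balls $B(\xi_i,3R_l)$ cover the unit balls of the class. The balls $B(\xi_i,R_l)$ are disjoint, so each $\xi_i$ has at most $n^{1/K}$ of the points $\xi_{i'}$ within distance $R_{l+1}/2$.

Let $\delta=c\lambda^{p_*}/R_l$, with $c>0$ a small constant. Let $f_{j,i}$ be the conditional expectation of $f_j\,e(P_{\xi_i})$ on a grid of cubes of side $\delta$. Then $|f_{j,i}|\le\mathbf 1_{B(e_j,2\rho)}$ and $\|f_{j,i}\|_r\le\|f_j\|_r$ for $r=1,2$. Also

$$|Ef_j(\xi_i+\zeta)-Ef_{j,i}(\zeta)|\le\lambda^{p_*}/2\qquad(|\zeta|\le3R_l).$$

Where $W>\lambda$, every $|Ef_j|$ exceeds $\lambda^{p_*}$. At such points $|Ef_{j,i}(\zeta)|\ge\frac12|Ef_j(\xi_i+\zeta)|$. Lemma 7 therefore gives

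$$|\{W>\lambda\}\cap B(\xi_i,3R_l)|\lesssim\lambda^{-p_*}R_l^\varepsilon\,\|f_{1,i}\|_2^2\prod_{j\ne1}\|f_j\|_1. \tag{7}$$

Suppose $|\xi_i-\xi_{i'}|>R_{l+1}/2$. By (F4), the mean of $e(P_{\xi_i-\xi_{i'}})$ on a grid cube in $[-2,2]^d$ is $O(\delta^{-1}R_{l+1}^{-1/k})=O(1/n)$. Schur's test on each cube then gives

$$\sum_i\|f_{1,i}\|_2^2\lesssim n^{1/K}\|f_1\|_2^2\le n^{1/K}\|f_1\|_1 .$$

Summing (7) over $i$ and $l$ proves (6). ∎

## 6. Reduction to transverse pieces

The usual broad–narrow iteration loses a constant factor at each scale, which would exclude the critical line. We avoid this loss by telescoping along Gaussians.

Let $\mathcal G$ be the affine group of $\mathbb R^d$, and let $\mathbb B$ be the closed unit ball. Write $\|\chi\|$ for the $C^{d+1}$ norm. For a complex measure $\nu$ with bounded integrable density, put

$$\nu_g(\chi)=\int\chi\circ g^{-1}\,d\nu,\qquad \mathcal M(g)=\sup\{|\nu_g(\chi)|:\operatorname{supp}\chi\subset\mathbb B,\ \|\chi\|\le1\}.$$

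Suppose $g_1\mathbb B\subset g_2\mathbb B$, and the linear part of $g_1^{-1}g_2$ has norm at most $K$, where $K\ge1$. Then

$$\mathcal M(g_1)\lesssim K^{d+1}\mathcal M(g_2). \tag{8}$$

Put $c_j^\rho(x)=e_j+\rho x$ and $\Theta(v)=\min(v,1/v)^\varepsilon$.

**Lemma 9.** *Let $0<\rho,\varepsilon<1$. If $\min_{0\le j\le d}\mathcal M(gc_j^\rho)\le b\,\Theta(|g|)$ for all $g\in\mathcal G$, then $|\nu(\mathbb R^d)|\le C(d,\rho,\varepsilon)\,b$.*

*Proof.* **Step 1.** There is $D=D(d)>0$ with the following property. For every $g$ and every $0<\kappa\le1/2$, there is an affine function $\ell$ with $|\nabla\ell|=1$ such that

$$|\nu_g(\chi)|\lesssim\kappa^{-D}b\,\Theta(|g|)\,\|\chi\|\quad\text{if }\operatorname{supp}\chi\subset\{|x|\le2/\kappa,\ |\ell|\ge\kappa\}. \tag{9}$$

Let $\delta=c\rho\kappa^{2d}$ with $c$ small, and put $t_z(x)=z+\delta x$. Call $z\in B(0,3/\kappa)$ *heavy* if $\mathcal M(gt_z)>C'\kappa^{-D'}b\,\Theta(|g|)$. Here $D'=D'(d)$ and $C'=C'(d,\rho)$ are large.

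Suppose that the heavy points do not all lie within $\kappa/2$ of one hyperplane. Then there are heavy points $z_0,\dots,z_d$, each at distance more than $\kappa/2$ from the affine span of the preceding ones. The affine map $h$ with $h(e_j)=z_j$ satisfies $\kappa^d\lesssim|h|\lesssim\kappa^{-d}$. Its linear part has norm $O(1/\kappa)$, and the inverse has norm $O(\kappa^{1-2d})$. So $t_{z_j}\mathbb B\subset hc_j^\rho\mathbb B$. By (8) and the hypothesis,

$$\min_j\mathcal M(gt_{z_j})\lesssim(\kappa\delta)^{-d-1}\kappa^{-d}\,b\,\Theta(|g|).$$

This contradicts heaviness. Hence all heavy points satisfy $|\ell|\le\kappa/2$ for a suitable $\ell$.

A smooth partition of unity at scale $\delta$ splits $\chi$ into $O((\kappa\delta)^{-d})$ pieces. Each is supported in a ball $t_z\mathbb B$ whose centre is not heavy. This proves (9).

**Step 2.** For $0<\eta\le\varepsilon$ we claim that

$$\mathcal M(g)\lesssim_\eta b\,|g|^\eta. \tag{10}$$

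The number $S=\sup_g|g|^{-\eta}\mathcal M(g)$ is finite, because the density of $\nu$ is bounded and integrable. Fix a smooth $\omega$ that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$.

Split a test function $\chi$ as $\chi\,\omega(\ell/\kappa)+\chi\,(1-\omega(\ell/\kappa))$. The first term is supported in an ellipsoid with semiaxes $4\kappa,2,\dots,2$. After that ellipsoid is rescaled to $\mathbb B$, the term has norm $O_d(1)$. The second term is covered by (9). Since $\Theta(v)\le v^\eta$, we get

$$S\le C_d\kappa^\eta S+C_\kappa b.$$

Taking $\kappa$ small proves (10).

A partition of unity at unit scale now gives

$$|\nu_g(\chi)|\lesssim b\,|g|^\eta\quad\text{if }|\partial^a\chi(x)|\le e^{-|x|}\text{ for all }|a|\le d+1. \tag{11}$$

**Step 3.** Let $\gamma(x)=e^{-|x|^2}$. Fix $g$ and $\kappa$, put $v=|g|$, and take $\ell$ from Step 1. Split $\chi=\gamma\,(1-e^{-\ell^2})$ into three parts.

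- The part $\chi\,\omega(\ell/\kappa)$ contributes $O(\kappa^2bv^\eta)$. To see this, use as coordinates $\ell/\kappa$ and the orthogonal projection of $x$ onto $(\nabla\ell)^\perp$. In these coordinates its derivatives are $O(\kappa^2)$ with Gaussian decay, so (11) applies.
- The part $\chi\,(1-\omega(\ell/\kappa))(1-\omega(\kappa|x|))$ is supported in $\{|x|\ge1/\kappa\}$. By Gaussian decay and (11), it contributes $O(\kappa bv^\eta)$.
- The remaining part contributes $O(\kappa^{-D_1}b\,\Theta(v))$ by (9), where $D_1=D+d+1$.

Choose $\eta=\varepsilon/(2D_1+1)$ and $\kappa=\frac12\min(1,v^{-2\eta})$. Then $|\nu_g(\chi)|\lesssim b\min(v,1/v)^\eta$.

Completing the square gives $\gamma e^{-\ell^2}=c\,\gamma\circ h^{-1}$, with $0<c\le1$ and $|h|=2^{-1/2}$. Therefore

$$|\nu_g(\gamma)|\le|\nu_{gh}(\gamma)|+Cb\min(v,1/v)^\eta .$$

Iterate this inequality. The determinants form a geometric progression, so the errors sum to $O(b)$. The remaining term tends to zero because the density of $\nu$ is bounded. Thus $|\nu_g(\gamma)|\lesssim b$ for every $g$. Take $g(x)=Rx$ and let $R\to\infty$. ∎

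## 7. Proof of the positive results

We need a known determinant inequality (see Gressman [G]). We include a short proof.

**Lemma 10.** *For $n\ge1$, $0<\beta<1$ and sets $Z_1,\dots,Z_n\subset\mathbb R^n$ of finite measure,*

$$\int_{Z_1\times\dots\times Z_n}|\det(x_1,\dots,x_n)|^{-\beta}\lesssim\prod_j|Z_j|^{1-\beta/n}.$$

*Proof.* The case $n=1$ is clear, and we use induction on $n$. Dilating each set separately, we may assume that all $|Z_j|=1$.

Write $x_j=(t_j,x_j')$, and let $h_j(t)$ be the measure of the slice of $Z_j$ at $t$. By symmetry it suffices to treat the region where $|t_1|$ is largest. There

$$|\det|=|t_1|\,\big|\det(x_j'-t_jx_1'/t_1)_{j\ge2}\big|.$$

By induction, the integral over $x_2',\dots,x_n'$ is at most a constant times

$$|t_1|^{-\beta}\prod_{j\ge2}h_j(t_j)^{1-\beta/(n-1)}.$$

By Hölder's inequality, integrating each factor over $|t_j|\le|t_1|$ gives at most $(2|t_1|)^{\beta/(n-1)}$. The powers of $|t_1|$ cancel, and it remains to integrate a constant over $Z_1$. ∎

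Let $p=p_*+t$ with $0<t<1$. We claim that

$$\|Ef\|_p^p\lesssim|Z|^{p-m}\qquad\text{whenever }|f|\le\mathbf 1_Z. \tag{12}$$

By (1) we may assume $|Z|=1$.

Write $\Delta(x_0,\dots,x_d)=|\det(x_1-x_0,\dots,x_d-x_0)|$. Take $\rho$ from Proposition 8, and put $B_j=B(e_j,\rho)$. Shrink $\rho$ so that $\Delta\asymp1$ on $\prod_jB_j$. Choose $\varepsilon>0$ with $\varepsilon p<\min(t,1-t)$. Let $\mathcal M_\xi$ be the function $\mathcal M$ of §6 for the measure $f\,e(P_\xi)\,dx$.

The left Haar measure on $\mathcal G$ is $dg=|\det T|^{-d-1}da\,dT$, where $g(x)=a+Tx$. For $h$ in a fixed neighbourhood of the identity, (8) gives

$$\mathcal M_\xi(gc_j^{\rho/2})\lesssim\mathcal M_\xi(ghc_j^\rho).$$

Average this over $h$, and apply Lemma 9 with radius $\rho/2$. We obtain the pointwise bound

$$|Ef(\xi)|^p\lesssim\int_{\mathcal G}\Theta(|g|)^{-p}\min_j\mathcal M_\xi(gc_j^\rho)^p\,dg. \tag{13}$$

Expanding the test functions in Fourier series on $[-2,2]^d$ gives

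$$\mathcal M_\xi(c_j^\rho)\lesssim\sum_{n\in\mathbb Z^d}(1+|n|)^{-d-1}|Ef_{j,n}(\xi)|,$$

where each $f_{j,n}$ is a modulation of $f\mathbf 1_{B_j}$ that does not depend on $\xi$. Bound the minimum over $j$ by the weighted geometric mean that defines $W$. Jensen's inequality and Proposition 8 give

$$\int\min_j\mathcal M_\xi(c_j^\rho)^p\,d\xi\lesssim\prod_j\int_{B_j}|f| .$$

Apply this to $f\circ g$ and use (1):

$$\int\min_j\mathcal M_\xi(gc_j^\rho)^p\,d\xi\lesssim|g|^{p-m}\int_{\prod_j B_j}\prod_j\mathbf 1_Z(gu_j)\,du .$$

Now integrate (13) in $\xi$ and insert this bound. For fixed $u$, change variables from $(a,T)$ to the points $x_j=gu_j$. The Jacobian is $\Delta(u)^d\asymp1$, and $\Delta(x)\asymp|g|$. Since $p-m-d-1=t-1$,

$$\|Ef\|_p^p\lesssim\int_{Z^{d+1}}\big(\Delta^{t-1+\varepsilon p}+\Delta^{t-1-\varepsilon p}\big)\,dx .$$

Both exponents lie in $(-1,0)$. Lemma 10, applied for each fixed $x_0$, bounds the integral by a constant. This proves (12).

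Estimate (12) is a restricted strong type $(q,p)$ bound with $1/q=1-m/p$, and here $q\le p$. We also have $\|Ef\|_\infty\le\|f\|_1$. Marcinkiewicz interpolation gives the strong bound on the line $1/q+m/p=1$ for every $p>p_*$. For $f$ supported in the unit cube, Hölder's inequality gives all larger $q$.

This proves the sufficiency in Theorem 2. Taking $f=\mathbf 1_{[0,1]^d}$ proves the sufficiency in Theorem 1.

## 8. Necessity

The condition $1/q+m/p\le1$ follows from (1), by taking $f=\mathbf 1_{[0,\delta]^d}$ and letting $\delta\to0$.

Since $|I|\le1$, it remains to show that $I\notin L^{p_*}$. Divergence for $p<p_*$ is due to [BS], and the endpoint for $d=2$ to [BGZZ]. We use their idea of sheared slabs.

Fix a nonzero smooth $\chi\ge0$ supported in $(0,1)^d$. Put $c=1/(10N)$ and

$$\Omega=\{\zeta\in[-c,c]^N:\zeta_{ke_1}\ge c/2\}.$$

Then $|E\chi|\gtrsim1$ on $\Omega$. For dyadic $\delta\le1/8$ consider the maps

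$$g(y)=\Big(a_0+\sum_{b\ge2}a_by_b+\delta y_1,\ y_2,\dots,y_d\Big),$$

where $a_0\in[\frac13,\frac12]\cap\delta\mathbb Z$ and $a_b\in[0,\frac1{6d}]\cap\delta\mathbb Z$. There are $\gtrsim\delta^{-d}$ such maps, and each sends the unit cube into itself. Put $\Omega_g=(g^*)^{-1}\Omega$. By (1),

$$\int_{\Omega_g}|E(\chi\circ g^{-1})|^{p_*}\gtrsim\delta^{p_*-m}=\delta^d .$$

Let $\Omega_g'$ be the projection of $\Omega_g$ to the coordinates $\xi_\alpha$ with $|\alpha|\ge2$. The function $E(\chi\circ g^{-1})$ is a convolution of $I$, in the $d$ linear coordinates, with a kernel of $L^1$ norm $\|\hat\chi\|_1$. Young's inequality gives

$$\int_{\mathbb R^d\times\Omega_g'}|I|^{p_*}\gtrsim\delta^d. \tag{14}$$

For $\xi\in\Omega_g$, comparing coefficients gives

$$\xi_{ke_1}\in\delta^{-k}[c/2,c],\qquad \frac{\xi_{(k-1)e_1}}{\xi_{ke_1}}=-ka_0+O(\delta),\qquad \frac{\xi_{(k-1)e_1+e_b}}{\xi_{ke_1}}=-ka_b+O(\delta)\quad(b\ge2).$$

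Since $k\ge3$, none of these coordinates is linear. Hence the sets $\Omega_g'$, over all $\delta$ and $g$, have bounded overlap. By (14), each dyadic $\delta$ contributes $\gtrsim1$ to $\int|I|^{p_*}$, so the integral diverges. This completes the proofs of Theorems 1 and 2. ∎
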